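\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Rt}{\mathcal{R}}
\newcommand{\Lf}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\begin{document}

\title{Scaling limit of the parafermionic observable\\ in the Fortuin--Kasteleyn model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Smirnov's conjecture on the parafermionic observable of the critical Fortuin--Kasteleyn model on the square lattice, for all cluster weights $1\le Q<4$ and all Jordan domains. Divided by $\delta^\sigma$, where $\delta$ is the mesh and $\sigma$ the spin, the observable converges locally uniformly to a constant times $(\Phi')^\sigma$, where $\Phi$ maps the domain onto a strip. The missing half of the discrete Cauchy--Riemann equations holds up to a power of $\delta$. The proof starts from the recently established convergence of the hull to SLE, and requires no rate for it. We also show that the boundary passage probability on a strip of width $L$ is asymptotic to a constant times $L^{-\sigma}$.
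\end{abstract}

\section{Introduction}

The Fortuin--Kasteleyn (FK) model with cluster weight $Q$ contains bond percolation and the Potts models, and is studied in both physics and probability. Its critical exponents were predicted by the Coulomb gas method~\cite{Nie}, and its hulls were conjectured to converge to Schramm--Loewner evolution (SLE)~\cite{RS}. In conformal field theory, an open hull carries a holomorphic field of fractional spin $\sigma$, called a parafermion.

Smirnov~\cite{Smi06} and Riva and Cardy~\cite{RC} found the lattice version of this field. It is the probability that the hull passes through an edge, weighted by a phase which records its winding. It obeys one half of the discrete Cauchy--Riemann equations. Smirnov conjectured that, after division by $\delta^\sigma$, it nevertheless converges to an explicit holomorphic function (see \cite[Conjecture~1]{DC} and \cite[Section~8.3]{DCS}), and he proved this for $Q=2$~\cite{Smi10}. For $Q=1$, Ikhlef and Ponsaing~\cite{IP} computed the boundary passage probability on a strip, which is the boundary value of the observable (see also~\cite{Zh26}). They proposed the study of such quantities for general domains and generic $Q$. Convergence of a modified observable for $Q=1$, in a restricted class of domains, is claimed in the preprint~\cite{Zh24}, which we do not use.

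The convergence of the hull to SLE for $1\le Q<4$ was recently proved in the preprint~\cite{OAI1}, through an observable with four boundary changes. We take this theorem as an input. By itself it gives no estimate of the right order for Smirnov's observable. Indeed, the hull visits an edge with probability about $\delta^{x_2}$, where $x_2<\sigma$, so the observable is what remains after a cancellation by a power of $\delta$. Earlier sharp lattice asymptotics away from $Q=2$, such as~\cite{GPS,DGLZ} for triangular site percolation and~\cite{OAI2} for the length of the FK hull, concern positive quantities. The continuum analogue of the observable was computed for SLE by Werness~\cite{Wer}.

Our method is a blow-up argument of the kind used in elliptic regularity~\cite{AL}. We divide the observable by its own unknown size, and show that every subsequential limit is a H\"older function of the domain and an SLE martingale. A Liouville theorem identifies all such functions. It also shows that the defect of holomorphicity is smaller than the observable by a power of $\delta$. The exact half of the Cauchy--Riemann equations then gives an almost conserved flux, which fixes the normalisation.

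Section~\ref{sec:model} defines the model and states the results. Section~\ref{sec:coupling} collects the lattice estimates. In Section~\ref{sec:bulk} we identify the limit up to normalisation, and in Section~\ref{sec:bdry} we determine the normalisation and the boundary passage probability. Section~\ref{sec:persp} lists some open questions.

\section{FK clusters, Temperley--Lieb loops and parafermions}
\label{sec:model}

\subsection{The loop model and its open path}

We tile the plane with unit squares, whose corners are alternately \emph{primal} and \emph{dual}. Each tile carries either its primal diagonal (it is \emph{open}) or its dual diagonal (it is \emph{closed}). It also carries two quarter-turn arcs, which join the midpoints of its sides and avoid this diagonal. Primal and dual paths are made of the diagonals present in the configuration. A \emph{strand} is a curve made of arcs.

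A \emph{lattice domain} is the interior of a simple polygon formed by a chain of primal diagonals (the wired arc), a chain of dual diagonals (the free arc), and two tile sides $a$ and $b$. The arcs inside it form closed loops and one path $\gamma$ from $a$ to $b$, with the wired arc on its left. Giving each loop the weight $\sqrt Q$ defines the critical FK measure with Dobrushin boundary conditions. We fix $1\le Q<4$ and put
\begin{equation}\label{eq:par}
\sqrt Q=2\sin\frac{\pi\sigma}{2},\qquad \frac13\le\sigma<1,\qquad
\kappa=\frac{8}{1+\sigma}\in(4,6],\qquad x_2=1-\frac\kappa8=\sigma-\frac{\kappa\sigma^2}{8}.
\end{equation}
The constants $c,C>0$ may change from line to line.

\subsection{The parafermionic observable}

For a simply connected domain $D$ with marked boundary points $a,b$, let $\Phi$ map $D$ conformally onto $\mathbb R\times(0,1)$, with $a\mapsto-\infty$ and $b\mapsto+\infty$. Every marked domain is equipped with a branch of $\log\Phi'$. In a lattice domain, let $W(e)\in\mathbb R$ be the direction of $\gamma$ as it crosses the side $e$. This angle is followed continuously along $\gamma$, and its initial value is the limit of $-\arg\Phi'$ along the normal at $a$. The observable is
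\[
F(e)=\Eb\big[e^{-i\sigma W(e)}\,\mathbf 1_{e\in\gamma}\big].
\]
If $e_1,\dots,e_4$ are the bottom, right, top and left sides of a tile $z$ of the domain, then~\cite{Smi06,RC,DC}
\begin{equation}\label{eq:CR}
F(e_1)+iF(e_2)-F(e_3)-iF(e_4)=0 .
\end{equation}
We set
\[
F_\pm(z)=\tfrac14\big(F(e_1)\pm F(e_2)+F(e_3)\pm F(e_4)\big).
\]
Up to a constant factor, $F_+$ is Smirnov's vertex observable. By~\eqref{eq:CR}, there is a function $H$ on the corners with $H(v')-H(v)=F(e)(v'-v)$ along each side $e=[v,v']$. When $H$ is interpolated bilinearly, the means of $\partial H$ and $\bar\partial H$ over a tile are $F_+$ and $F_-$. The missing half of the Cauchy--Riemann equations is therefore $F_-=0$.

\subsection{Strip geometry}

A straight wall of tiles is \emph{reflecting} if its sides are joined in consecutive pairs by half-turns. This corresponds to a zigzag wired or free arc. As in~\cite{IP}, consider an infinite vertical strip of odd width $L$ with reflecting walls, defined as the limit of long rectangles. Its measure is invariant under a shift by two rows. We denote by $\wh P_b^{(L)}$ the probability that $\gamma$ uses a given boundary half-turn.

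\subsection{Statement of results}

For every $1\le Q<4$ there are constants $\lambda_Q\in(0,\infty)$ and $\beta>\sigma$ with the following properties.
\begin{itemize}
\item Let $(D,a,b)$ be a bounded Jordan domain with two distinct marked points. Let $D_\delta$ be lattice domains with tiles of side $\delta$, whose two arcs converge uniformly, as curves, to those of $D$, and whose branches of $\log\Phi'$ converge. Then (see Section~\ref{sec:flux})
\begin{equation}\label{eq:main}
\delta^{-\sigma}F_+(z)\longrightarrow\lambda_Q\,\Phi'(z)^\sigma
\qquad\text{uniformly on compact subsets of $D$.}
\end{equation}
\item In every lattice domain, however rough its boundary, a tile $z$ at a distance of $d$ lattice units from the boundary satisfies (see Sections~\ref{sec:rec} and~\ref{sec:flux})
\begin{equation}\label{eq:bounds}
|F_+(z)|\le C\,d^{-\sigma},\qquad |F_-(z)|\le C\,d^{-\beta}.
\end{equation}
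\item The boundary passage probability satisfies
\begin{equation}\label{eq:Pb}
\wh P_b^{(L)}\sim\frac{\lambda_Q}{\cos(\pi\sigma/2)}\,L^{-\sigma}\qquad(L\to\infty).
\end{equation}
For percolation, the formula of~\cite{IP} then gives $\lambda_1=3^{3/2}\,2^{-2/3}\,\Gamma(1/3)^2/\Gamma(1/6)^2$ (see Section~\ref{sec:perco}).
\end{itemize}

\section{The coupling approach}
\label{sec:coupling}

\subsection{Known results}

We use freely the FKG inequality, monotonicity in the boundary conditions, the Markov property and self-duality~\cite{Gri}, as well as the Koebe and Beurling estimates~\cite{Pom}. Our main input is the following.

\begin{thm}[\cite{OAI1}, Theorem 1.1(i)]\label{thm:SLE}
Suppose that the two arcs of rescaled lattice domains converge uniformly to those of a bounded Jordan domain $(D,a,b)$, as the mesh tends to zero. Then $\gamma$ converges in law, uniformly up to reparametrisation, to chordal ${\rm SLE}_\kappa$ in $(D,a,b)$.
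\end{thm}

In~\cite{OAI1} the primal graph is bounded by a simple polygon. To reach this form we delete the parts of the graph attached along the free arc by a single vertex. Their diameters tend to zero, and they do not affect the law of the rest.

An \emph{arm} is a primal or dual path crossing an annulus. We call primal and dual the two \emph{colours}.

\begin{thm}[\cite{DMT}, see also \cite{DST}]\label{thm:RSW}
\begin{enumerate}
\item A discrete quadrilateral whose extremal distance is bounded above is crossed with probability at least $c$. If the extremal distance is bounded below, it is crossed with probability at most $1-c$. Both bounds hold for all boundary conditions.
\item Changing the boundary conditions of an annulus changes by a bounded factor the probability of events supported at a proportional distance from its boundary.
\item In the plane, five arms of colours primal, dual, primal, dual, primal join the radii $s<t$ with probability at most $C(s/t)^2$. Prescribing macroscopic landing intervals for alternating arms changes their probability by a bounded factor.
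\end{enumerate}
\end{thm}

Part 1 has two standard consequences. An arm from radius $s$ to radius $t$, in an annulus or in an unexplored sector of it, has conditional probability at most $C(s/t)^c$. Revealing clusters one at a time, $j$ distinct clusters cross the annulus with probability at most $(C(s/t)^c)^j$.

\subsection{Arm events}

In Sections~\ref{sec:coupling} and~\ref{sec:bulk} the origin is the centre of a tile, and $\Lambda_r$ is the block of $(2\lfloor r\rfloor+1)^2$ tiles around it. The next lemma adapts a variance argument which is known for percolation~\cite{Gar}.

\begin{lm}\label{lm:four}
For all boundary conditions, four strands cross $\Lambda_R\setminus\Lambda_r$ with probability at most $Cr/R$.
\end{lm}
\begin{proof}
By Theorem~\ref{thm:RSW}, it suffices to bound the probability $\pi_4$ of four alternating arms in the plane. Place about $(R/r)^2$ disjoint translates $S_i$ of $\Lambda_{2r}$ in $\Lambda_{R/2}$, and let $S_i'\subset S_i$ be the corresponding translates of $\Lambda_r$. Let $O_i$ and $O_i^*$ be the events that $S_i'$ is surrounded in $S_i$ by a primal and by a dual circuit. Write $\Eb_i$ and $\Pb_i$ for conditioning on the outside of $S_i$, and put
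\[
Y_i=\mathbf 1_{O_i}-\mathbf 1_{O_i^*},\qquad X_i=Y_i-\Eb_iY_i .
\]
Both $Y_i$ and $\Eb_jY_j$ are increasing. For $i\ne j$, FKG gives $\Eb[X_iX_j]=-\Eb[X_i\,\Eb_jY_j]\le0$. Hence $\Eb|\sum_iX_i|\le CR/r$.

Let $A$ be the event that a primal path crosses $\Lambda_R$ horizontally. Let $A^+$ and $A^-$ be the events that $A$ occurs once $S_i'$ is made entirely open, or entirely closed. We have $A=A^+$ on $O_i$, and $A=A^-$ on $O_i^*$. Since $\Pb_i(O_i),\Pb_i(O_i^*)\ge c$, FKG gives
\[
\Eb_i[X_i\mathbf 1_A]\ge c\big(\Pb_i(A|O_i)-\Pb_i(A|O_i^*)\big)\ge c\,\Pb_i(A^+\setminus A^-).
\]
Landing the four arms on the four sides of $\Lambda_R$ shows that $\Pb(A^+\setminus A^-)\ge c\pi_4$. Summing over $i$, we obtain $(R/r)^2\pi_4\le CR/r$.
\end{proof}

Let $U$ be a lattice approximation, within a bounded distance, of a large dilate of a fixed square or smooth Jordan domain. Arms in $U$ may use only its random tiles. We say that a point $y$ is \emph{$(s,t)$-bad} in either of two cases, which refer to the annulus of radii $s<t$ around $y$:
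\begin{itemize}
\item $B(y,t)\subset U$, and there are four disjoint primal arms, together with two dual arms which are not dual-connected in the annulus;
\item $y\in\partial U$, and there are three disjoint arms, not all of the same colour.
\end{itemize}

\begin{lm}\label{lm:bad}
Take an $s$-net of a ball of radius $t$, or of the part of $\partial U$ in such a ball. The expected number of its $(s,t)$-bad points is at most $C(s/t)^c$. This holds for all boundary conditions, and conditionally on the outside of the concentric ball of radius $2t$.
\end{lm}
\begin{proof}
In the bulk, a bad point has the five arms of Theorem~\ref{thm:RSW} and one further disjoint arm. We argue as for the six-arm bound of~\cite{DMT}. Reveal the annulus of radii $t/2$ and $t$, which is crossed by a bounded expected number of strands. Continue one of them inwards. Starting from it, reveal five arms, each as close as possible to those already found. The sixth arm must cross the unexplored sector. So a point is bad with probability at most $C(s/t)^{2+c}$.

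On the boundary, either the first two or the last two arms have different colours. Reveal the extremal such pair, starting from that side of $\partial U$. The third arm then costs $C(s/t)^c$. It remains to bound the expected number of net points $y$ with two arms of different colours.

We may restrict to $y\in B(y_0,t/10)$, where $y_0\in\partial U$. Each such ball $B(y,s)$ is visited by a strand of $V=U\cap B(y_0,t/2)$ started on the outer circle and stopped on leaving the random tiles of $V$. The expected number of these strands which reach $B(y_0,t/4)$ is bounded. Explore one of them alone. Whenever it enters a new ball $B(y,s)$, Theorem~\ref{thm:RSW} gives probability at least $c$ to the following event: inside $B(y,4s)\setminus B(y,2s)$, each of its two sides is joined to $\partial U$ by a path of the colour of that side. The strand is then trapped, and visits only boundedly many new balls. So it visits a bounded expected number of balls.
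\end{proof}

\subsection{Link patterns}

Write $F_\pm(D)$ for the observables at the tile $0$ of a lattice domain $D\supset\Lambda_r$, and condition on the tiles outside $\Lambda_r$. If $\gamma$ does not reach $\Lambda_r$, the conditional value of $F_\pm$ is zero. Otherwise it depends only on the \emph{link pattern} of $\Lambda_r$. This consists of the side where $\gamma$ first enters, the value of $W$ there, the side where $\gamma$ last leaves, and the pairing of the other boundary sides by outside strands. Indeed, the turning of each outside strand is determined by these data.

\begin{defn}
We denote by $N_\pm(r)$ the largest modulus of this conditional value, over all link patterns of $\Lambda_r$.
\end{defn}

Thus
\begin{equation}\label{eq:triv}
|F_\pm(D)|\le N_\pm(r)\,\Pb(\gamma\text{ meets }\Lambda_r).
\end{equation}
Let $\Rt_r$ and $\Lf_r$ be the events that $\Lambda_r$ lies entirely to the right, and entirely to the left, of $\gamma$. The path $\gamma$ traces the outer boundary of the cluster of the wired arc, so $\Rt_r$ is decreasing and $\Lf_r$ is increasing. The next lemma says that these left-passage probabilities control the whole law of the link pattern.

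\begin{lm}\label{lm:couple}
Let $\mu$ be the measure of a lattice domain containing $\Lambda_{3s}$. Let $E$ be a set of tiles outside $\Lambda_{3s}$ whose primal diagonals, together with the wired arc, form a connected set. Put $\mu'=\mu(\,\cdot\,|E\text{ open})$. There is $c_0>0$, depending only on $Q$, such that for $1\le r\le c_0s$ the values of $F_\pm$ under $\mu$ and $\mu'$ differ by at most
\[
C N_\pm(r)\Big[\eta+\big(\mu(\Rt_r)-\mu'(\Rt_r)\big)+\big(\mu'(\Lf_r)-\mu(\Lf_r)\big)+\mathbf 1_{Q=1}\frac rs\Big],
\qquad \eta=1-\frac{\mu'(\Rt_{2s})}{\mu(\Rt_{2s})}.
\]
The same holds with the colours, and $\Rt$ and $\Lf$, exchanged.
\end{lm}
\begin{proof}
We may assume that $\eta$ is small. We also write $E$ for the event that $E$ is open.

\emph{Step 1: densities.} Let $\mathcal C$ be the union of the primal clusters meeting $\Lambda_{2s}$. On $E\cap\Rt_{2s}$, it avoids $E$ and the wired arc. Given such a $\mathcal C$, the law of the remaining tiles is dominated by $\mu(\,\cdot\,|\Lambda_{2s}\text{ closed})$. Apply FKG to this law and sum over $\mathcal C$. This gives
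\[
\mu(E\cap\Rt_{2s})\le\mu(E\,|\,\Lambda_{2s}\text{ closed})\,\mu(\Rt_{2s}).
\]
The density of $\mu'$ with respect to $\mu$ on $\Lambda_{2s}$ is increasing. Its minimum is $\mu(E|\Lambda_{2s}\text{ closed})/\mu(E)\ge1-\eta$. In particular, the two laws on $\Lambda_{2s}$ are within $\eta$ in total variation.

Let $O$ be the event that a primal circuit surrounds $\Lambda_s$ in $\Lambda_{2s}$. Conditioning on the innermost circuit gives $\mu(E|O)\ge\mu(E|\Lambda_s\text{ open})$. So the density on $\Lambda_s$ is at most $\mu'(O)/\mu(O)\le1+C\eta$. It is therefore $1+O(\eta)$ for every configuration in $\Lambda_s$.

\emph{Step 2: connectivities.} Couple $\omega\sim\mu$ and $\omega'\sim\mu'$ so that, outside an event of probability at most $\eta$, they agree on $\Lambda_s$. Given agreement, couple the conditional laws so that $\omega\le\omega'$. The tiles outside $\Lambda_r$ partition the primal corners of $\partial\Lambda_r$ into $k$ classes in $\omega$, and into $k'\le k$ classes in $\omega'$. The partitions coincide if $k=k'$.

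Let $m$ be the number of primal clusters of the annulus $\Lambda_s\setminus\Lambda_r$ which cross it. Given the annulus, $k$ and $k'$ lie in a fixed interval of length $m$, and they are equal if $m\le1$. For $Q=1$ we simply use $\mu(m\ge2)\le Cr/s$, from Lemma~\ref{lm:four}.

Let $Q>1$. Fix the configuration in the annulus, and let $\Eb,\Eb'$ be the two expectations given in addition that $\Lambda_r$ is closed. Opening all of $\Lambda_r$ multiplies the weight by a constant times $Q^{-k}$. So Step 1 gives $\Eb'[Q^{-k}]/\Eb[Q^{-k}]=1+O(\eta)$. Under a monotone coupling of these two conditional laws, the partitions therefore differ with probability at most $C\eta Q^m$.

Any other configuration in $\Lambda_r$ tilts both laws of the partition by the same function, whose values have ratios at most $Q^m$. Given any configuration in $\Lambda_s$, the two laws are thus within $C\eta Q^{2m}$ in total variation. In our coupling, the conditional probability of $k\ne k'$ is at most the conditional mean of $k-k'$, hence at most $C\eta\,mQ^{2m}$. If $c_0$ is small, $mQ^{2m}$ has bounded expectation.

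\emph{Step 3: the open path.} The two remaining terms in the bracket, plus $2\eta$, bound the probability that exactly one of $\gamma,\gamma'$ meets $\Lambda_r$. Suppose that both meet it, that $\omega\le\omega'$, and that the partitions agree. Then the dual partitions agree too. By monotonicity, so do the class joined to the wired arc and the dual class joined to the free arc. This determines the pairing and the entry and exit sides.

The left side of $\gamma$, up to its entry in $\Lambda_r$, contains a primal path from the wired arc to $\Lambda_r$. This path is also present in $\omega'$. So the initial parts of $\gamma$ and $\gamma'$ are isotopic outside $\Lambda_r$, and they enter with the same $W$. The link patterns coincide, and the lemma follows.
\end{proof}

\subsection{Explored domains}

For a marked domain $D\ni0$, let $\varphi:\Db\to D$ be conformal, with $\varphi(0)=0$ and $\varphi'(0)=\rho>0$. Let $a,b$ correspond to $e^{i\alpha_a},e^{i\alpha_b}$, and put
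\[
\theta=\tfrac12(\alpha_a-\alpha_b)\in(0,\pi),\qquad \chi=\tfrac12(\alpha_a+\alpha_b-\pi).
\]
Since $\pi\Phi(\varphi(w))=\log\frac{w-e^{i\alpha_a}}{w-e^{i\alpha_b}}$ up to a constant, we have
\begin{equation}\label{eq:M}
M(D):=\Phi'(0)^\sigma=\Big(\frac{2\sin\theta}{\pi\rho}\Big)^{\sigma}e^{-i\sigma\chi}.
\end{equation}
The branch of $\log\Phi'$ is encoded by the real number $\chi=-\arg\Phi'(0)$. The turning of a simple curve is invariant under isotopy. So when a piece of $\gamma$ is removed, the branch which preserves $W$ is obtained by following $\alpha_a$ and $\alpha_b$ continuously.

\begin{defn}
Marked domains \emph{converge} if $\varphi$ converges locally uniformly and $\alpha_a,\alpha_b$ converge, with a limit such that $\rho>0$ and $0<\theta<\pi$. A convergent sequence of rescaled lattice domains is \emph{tame} if the following holds for every closed arc $I$ of the unit circle avoiding the two limiting marked points: every subsequence of the curves $\varphi_n(I)$ has a further subsequence converging uniformly, up to reparametrisation, to a simple curve.
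\end{defn}

Uniform approximations of a Jordan domain are tame. So are rectangles converging to a strip or a half-plane, when each point at infinity is marked.

Domains produced by an exploration need not have Jordan limits. As in~\cite{CN,OAI1}, we treat them with arm estimates. In a domain $U$ as in Lemma~\ref{lm:bad}, follow some strands from $\partial U$. Each fills a corridor of half-tiles, and we remove these corridors. Suppose that the component of $0$ has exactly two tile sides in its boundary. It is then a lattice domain, and the conditional law in it is its Dobrushin measure. We call it an \emph{explored domain}. We need two cases: either $U$ is a smooth lattice domain and only $\gamma$ is followed, or $U$ is a box with any link pattern and all the strands from $\partial U$ are followed.

\begin{lm}\label{lm:tame}
Let $U$ have size $R_n\to\infty$, and let $D_n$ be an explored domain, on the event that $\rho(D_n)/R_n$ exceeds a fixed positive number. Every subsequence has a further subsequence along which the $D_n$ can be coupled so that, almost surely, either $\sin\theta(D_n)\to0$, or $D_n/R_n$ converges (up to the branch) and is tame.
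\end{lm}
\begin{proof}
Rescale by $R_n$. By duality we may consider only the wired arc $w$ of $D_n$, oriented with $D_n$ on its right. An \emph{$(\eta,\ell)$-pinch} is a pair of edges $x,y$ of $w$, at distance at most $\eta$, which cut $w$ into three pieces of diameter at least $\ell$. We claim that for small $\ell$,
\begin{equation}\label{eq:pinch}
\lim_{\eta\to0}\limsup_{n\to\infty}\Pb(w\text{ has an $(\eta,\ell)$-pinch})=0 .
\end{equation}

Allow dual paths to move freely outside $U$, but never across $w$. From the left side of every edge of $w$, a dual path leads to infinity: either the edge lies on $\partial U$, or we follow the strand which revealed it back to $\partial U$. Given a pinch, let $t$ be the least radius such that the left sides of $x$ and $y$ are joined by a dual path $p\subset B(x,t)$.

Consider an annulus around $x$ whose radii lie in $[2\eta,\ell/3]$ and on the same side of $t$. Four disjoint pieces of $w$ cross it. Two dual paths which are not dual-connected in the annulus also cross it. Below $t$, these are the paths from $x$ and $y$ to infinity. Above $t$, note that $p$ and the middle piece of $w$ form a closed curve which separates the left side of that piece from the first piece. Each of these two pieces contains a point outside $B(x,\ell/3)$. The dual path from the enclosed point to infinity must meet $p$, so it crosses the annulus once on each side of the closed curve.

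Fix $\ell'\ll\ell$. If $x$ is at distance at least $\ell'$ from $\partial U$, nearby net points are bad at the scales from $C\eta$ to $\ell'/C$, apart from a bounded range around $t$. Otherwise, nearby boundary points are bad at the scales from $C\ell'$ to $\ell/C$, with the same exception. Indeed, at most one of the two dual paths meets the outside of $U$, and at most two of the four pieces of $w$ use fixed boundary edges. Apply Lemma~\ref{lm:bad} above and below $t$, and sum over dyadic $t$. The probability of a pinch is at most
\[
C(\ell')\,\eta^c\log(1/\eta)+C(\ell)\,\ell'^{\,c}\log(1/\ell'),
\]
which proves~\eqref{eq:pinch}.

By Skorokhod's theorem, we may assume that the conformal data converge, and that for every $\ell$ there is a random $\eta(\ell)>0$ with no $(\eta(\ell),\ell)$-pinch for large $n$. Suppose that $\sin\theta$ does not tend to zero, and let $\varphi_n(I)\subset w$. The two remaining pieces of $w$ have harmonic measure, and hence diameter, bounded below. For small $\ell$, two points of $\varphi_n(I)$ at distance less than $\eta(\ell)$ therefore bound a piece of diameter less than $\ell$. By the pigeonhole principle, $\varphi_n(I)$ can be cut into $O(\eta(\ell)^{-2})$ pieces of diameter $O(\ell)$. This gives precompactness, and the same property makes every limit simple.
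\end{proof}

\section{The observable in the bulk}
\label{sec:bulk}

\subsection{Definitions}

We fix exponents $\beta\in(\sigma,1)$ and $\nu\in(0,1)$ such that
\begin{equation}\label{eq:beta}
\beta-x_2<\nu/2,\qquad\text{and also}\quad \nu<(1-\beta)/2\quad\text{if $Q=1$.}
\end{equation}
For $Q>1$ this is possible because $\sigma-x_2=(8-\kappa)^2/(8\kappa)<1/2$ when $4<\kappa\le6$. For $Q=1$ we take $\beta=0.35$ and $\nu=0.3$. We measure the size of the observables by
\[
A_\pm(R)=\max_{1\le r\le R}r^\beta N_\pm(r).
\]
We fix one sign and omit it. If $A\equiv0$ there is nothing to prove. We take a sequence $R_n\to\infty$ and put $Z_n=R_n^{-\beta}A(R_n)$, so that
\begin{equation}\label{eq:N}
N(tR_n)\le t^{-\beta}Z_n\qquad(1/R_n\le t\le1).
\end{equation}
All limit domains in this section have $\rho\le1$.

\begin{defn}
A marked domain $\wt D$ is \emph{$\eps$-close} to $D$ if their angles $\alpha_a,\alpha_b$ differ by at most $\eps$, and $\wt\varphi^{-1}\circ\varphi$ is defined on $\{|w|\le1-\eps\}$ and moves these points by at most $\eps/10$.
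\end{defn}

\subsection{Regularity}

\begin{prop}\label{prop:reg}
Let $D_n/R_n\to D$ and $\wt D_n/R_n\to\wt D$ be tame, with $\wt D$ $\eps$-close to $D$. Then
\[
\limsup_{n\to\infty}\frac{|F(D_n)-F(\wt D_n)|}{Z_n}\le\frac{C\rho^{-\beta}\eps^\nu}{\sin\theta}.
\]
\end{prop}
\begin{proof}
We take $\rho=1$. In general, all lengths are multiplied by $\rho$, and~\eqref{eq:N} gives the factor $\rho^{-\beta}$. By~\eqref{eq:triv} and~\eqref{eq:N}, the left side is bounded. So we may assume that $\eps$ and $\eps'=C\eps\log(1/\eps)/\sin\theta$ are small. We may also pass to subsequences.

Let $D^0=\varphi((1-2\eps)\Db)$, marked at the angles $\alpha_a,\alpha_b$, and fix lattice domains $D_n^0$ which approximate $R_nD^0$ uniformly. By Cauchy's estimate, in either disc coordinate $D^0$ is star-shaped, and its boundary and marked points are within $O(\eps)$ of those of the disc. We use nothing else about $D^0$, so it suffices to compare $D_n$ with $D_n^0$.

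\emph{Step 1: intermediate domains.} In the disc coordinate, prolong the wired arc of $D^0$ at each end by a path of diameter $O(\eps)$ outside $D^0$. Let each path end with a radial segment at an interior point of the free arc. The spherical area of $\varphi_n(\Db)$ is bounded. By Fubini's theorem, we can choose the directions of the two segments, in small fixed intervals, so that the spherical derivative of $\varphi_n$ is bounded in $L^2$ along them. Their images under $\varphi_n$ are then equicontinuous.

Following the images by primal diagonals, we extend the wired arc of $D_n^0$ to a crosscut of $D_n$. Let $D_n^+$ be the lattice domain containing $0$ whose wired arc is this crosscut. It is obtained from $D_n$ by opening all tiles on or behind the crosscut. In turn, $D_n^0$ is obtained from $D_n^+$ by closing all tiles outside $D_n^0$. Lemma~\ref{lm:couple} applies to both operations. In both, $\gamma$ reaches its new starting point while staying within $O(\eps)$ of $a$ in the disc coordinate. So $D_n^0$ inherits the same branch from $D_n$ and from $\wt D_n$.

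By tameness, the boundary of $D_n^+/R_n$ converges uniformly along a subsequence. The limit is a crosscut of $D$ together with a simple curve in the complement of $D$, so it bounds a Jordan domain $D^+$. Exchanging the colours, we obtain $D_n^-$ and a Jordan domain $D^-$. The measure of $D_n$ lies stochastically between those of $D_n^-$ and $D_n^+$.

\emph{Step 2: left-passage probabilities.} Let $X$ be one of $D^0,D^+,D^-$. We work in the disc coordinate. A Brownian motion started within $O(\eps)$ of the circle travels a distance $t$ before exiting with probability $O(\eps/t)$. Hence the harmonic measures of the wired arcs of $X$ and $D$ differ by $O(\eps\log(1/\eps))$ on $\{|w|\le3/4\}$.

These harmonic measures are ${\rm Im}\,\Phi_X$ and ${\rm Im}\,\Phi_D$, and $|\Phi_D'|$ is comparable to $\sin\theta$ there. After a real translation of $\Phi_X$, the map $\Phi_D^{-1}\circ\Phi_X$ thus moves the points $|z|\le1/10$ by less than $\eps'/2$. It sends SLE in $X$ to SLE in $D$.

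Let $p(t)$ be the probability that $[-t,t]^2$ lies to the right of SLE in $D$. By Theorem~\ref{thm:SLE}, for $\eps'<t\le1/20$,
\begin{equation}\label{eq:sandwich}
\text{all limit points of }\Pb(\Rt_{tR_n})\text{ lie in }[\,p(t+\eps'),\,p(t-\eps')\,]
\end{equation}
in the domains $D_n^0$ and $D_n^\pm$. By monotonicity, this also holds in $D_n$. The analogous statement holds for $\Lf$, with a function $p^*$.

\emph{Step 3: choice of radii.} Put $s_0=1/200$. Suppose that a box lies to the right of $\gamma$ and is dual-connected to a dual circuit around a larger box. Then the larger box also lies to the right of $\gamma$. By FKG, Theorem~\ref{thm:RSW} and~\eqref{eq:sandwich}, we get $p(5s_0)\ge c\,p(s_0)>0$, and likewise for $p^*$.

Since $p$ and $p^*$ are monotone, the pigeonhole principle gives $s\in[s_0,2s_0]$ such that $\log p$ and $\log p^*$ vary by at most $C\eps'$ on $[2s-\eps',2s+\eps']$. Similarly, for $r_0\gg\eps'$ there is $r\in[r_0,2r_0]$ such that $p$ and $p^*$ vary by at most $C\eps'/r_0$ on $[r-\eps',r+\eps']$. Apply Lemma~\ref{lm:couple} twice, with radii $rR_n$ and $sR_n$. By~\eqref{eq:N},
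\[
\limsup_n\frac{|F(D_n)-F(D_n^0)|}{Z_n}\le Cr_0^{-\beta}\Big(\frac{\eps'}{r_0}+\mathbf 1_{Q=1}\,r_0\Big).
\]
For $Q>1$ we take $r_0=c_0s_0/2$ and obtain $C\eps'$. For $Q=1$ we take $r_0=\sqrt{\eps'}$ and obtain $C\eps'^{\,(1-\beta)/2}$. Both are at most $C\eps^\nu/\sin\theta$.
\end{proof}

\subsection{Martingale property and symmetries}

Run chordal ${\rm SLE}_\kappa$ in $D$. Parametrise it so that the remaining domain $D_s$ has conformal radius $\rho e^{-s}$, until the time $T$ when $0$ is disconnected from $b$. Then $\varphi_s=\varphi\circ h_s$, where $h_s$ is the inverse radial Loewner map of the disc. By~\cite{SW}, $d\alpha_a=\sqrt\kappa\,dB+\frac{\kappa-6}{2}\cot\theta\,ds$ and $d\alpha_b=-\cot\theta\,ds$. Equivalently,
\begin{equation}\label{eq:SDE}
d\theta=\frac{\sqrt\kappa}{2}\,dB+\frac{\kappa-4}{4}\cot\theta\,ds,\qquad
d\chi=\frac{\sqrt\kappa}{2}\,dB+\frac{\kappa-8}{4}\cot\theta\,ds,
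\end{equation}
and $T$ is the time when $\theta$ reaches $0$ or $\pi$.

\begin{prop}\label{prop:f}
Along a subsequence, there is a continuous function $f$ on marked domains with $\rho\le1$ such that $F(D_n)/Z_n\to f(D)$ for every tame sequence $D_n/R_n\to D$. It has the following properties.
\begin{enumerate}
\item $|f(D)|\le C\rho^{-\beta}$, and $|f(D)-f(\wt D)|\le C\rho^{-\beta}\eps^\nu/\sin\theta$ if $\wt D$ is $\eps$-close to $D$.
\item $f(D)=\Eb[f(D_s)\mathbf 1_{s<T}]$ for all $s>0$.
\item Changing the branch by $\chi\to\chi+2\pi$ multiplies $f$ by $e^{-2\pi i\sigma}$. Rotating $D$ by $\pi/2$ and exchanging $a$ and $b$, with $\chi\to\chi+3\pi/2$, multiplies $f$ by $\pm e^{-3\pi i\sigma/2}$, where the sign is that of $F_\pm$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a countable dense family of smooth Jordan domains, each with a uniform lattice approximation. By~\eqref{eq:triv} and~\eqref{eq:N}, a diagonal extraction makes $F/Z_n$ converge on this family. By Proposition~\ref{prop:reg}, the limit extends continuously, and the convergence extends to all tame sequences. Property 1 follows for smooth domains. It extends to all domains on approximating $\varphi(w)$ by $\varphi(tw)$, with $t\uparrow1$.

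By the same approximation, it suffices to prove property 2 for smooth $D$. Explore $\gamma$ in its lattice approximation until the conformal radius falls below $\rho e^{-s}R_n$. By the Markov property, $F$ is the expectation of its value in the explored domain, counted as zero if $0$ is disconnected first.

Use Theorem~\ref{thm:SLE} to couple the curves so that they converge uniformly. The conformal radius of the limit decreases strictly until time $T$, and $T\ne s$ almost surely. On $\{T<s\}$, the lattice exploration therefore does not reach the threshold for large $n$. On $\{T>s\}$, the explored domains converge to $D_s$, and Lemma~\ref{lm:tame} allows us to assume that they are tame. Property 2 follows by bounded convergence.

Property 3 holds exactly on the lattice. A quarter turn about the centre of a tile exchanges the colours, and reversing $\gamma$ puts the primal colour back on its left. This adds $3\pi/2$ to $W$ and exchanges the horizontal and vertical sides.
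\end{proof}

\subsection{Exact solution}

\begin{prop}\label{prop:liouville}
We have $f=\lambda M$ for some $\lambda\in\mathbb C$. In the case of $F_-$, we have $\lambda=0$.
\end{prop}
\begin{proof}
By It\^o's formula, $e^{x_2s}\sin^\sigma\theta_s$, stopped at $T$, is a martingale. Weighting by it gives the two-sided radial measure $\Pb^*$. Under this measure $T=\infty$, and~\eqref{eq:SDE} becomes
\[
d\theta=\frac{\sqrt\kappa}{2}\,dB+\cot\theta\,ds,\qquad d\chi=\frac{\sqrt\kappa}{2}\,dB .
\]
The function $g=\rho^{x_2}f/\sin^\sigma\theta$ satisfies
\begin{equation}\label{eq:g}
g(D)=\Eb^*[g(D_s)].
\end{equation}
The process $\log\sin\theta_s\le0$ has drift $x_2\sin^{-2}\theta_s-1$, so that
\begin{equation}\label{eq:ito}
x_2\int_0^s\Eb^*[\sin^{-2}\theta_u]\,du\le s-\log\sin\theta_0 .
\end{equation}
For any two starting points, there is therefore a common sequence $s\to\infty$ along which $\Eb^*[\sin^{-2}\theta_s]$ is bounded. We now remove the variables of $g$ one at a time.

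\emph{Step 1: the shape.} Let $\wt D$ be the disc with the same $\rho,\theta,\chi$ as $D$, and drive both evolutions by the same Brownian motion. By Koebe's theorem and the maximum principle, $|1/\varphi(w)-1/(\rho w)|\le5/\rho$ on $\Db$. Hence the functions
\[
G(\zeta)=\frac{\rho e^{-s}}{\varphi_s(1/\zeta)},\qquad \wt G(\zeta)=\frac{\rho e^{-s}}{\wt\varphi_s(1/\zeta)}\qquad(|\zeta|>1)
\]
differ by at most $5e^{-s}$. They are univalent and equal to $\zeta+O(1)$ at infinity, so $|\wt G'(\zeta)|\ge1-|\zeta|^{-2}$ by L\"owner's distortion inequality. For $|\zeta|\ge1+\eps$, Koebe's theorem shows that the image of $B(\zeta,\eps/10)$ under $\wt G$ contains $B(\wt G(\zeta),c\eps^2)$. Thus $\wt D_s$ is $\eps$-close to $D_s$, with $\eps=Ce^{-s/2}$. Property 1 and~\eqref{eq:g} give
\[
|g(D)-g(\wt D)|\le C(\rho e^{-s})^{x_2-\beta}\,e^{-\nu s/2}\,\Eb^*[\sin^{-2}\theta_s].
\]
By~\eqref{eq:beta} and~\eqref{eq:ito}, this tends to zero along a sequence. So $g$ depends only on $(\rho,\theta,\chi)$.

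\emph{Step 2: the angle $\theta$.} Start from $(\rho,\theta,\chi)$ and $(\rho,\wt\theta,\chi)$, again with the same Brownian motion. The two processes $\chi_s$ coincide. Since $\cot'\le-1$, we have $|\theta_s-\wt\theta_s|\le\pi e^{-s}$. Applying property 1 to discs, we obtain
\[
|g(\rho,\theta,\chi)-g(\rho,\wt\theta,\chi)|\le C(\rho e^{-s})^{x_2-\beta}\,e^{-\nu s}\,\Eb^*[\sin^{-2}\theta_s+\sin^{-2}\wt\theta_s].
\]
This also tends to zero along a sequence. So $g=g(\rho,\chi)$, and $|g|\le C\rho^{x_2-\beta}$.

\emph{Step 3: the winding.} By property 3, $g$ has a Fourier expansion $\sum_m g_m(\rho)e^{-im\chi}$. Here $m\in\sigma+4\Zb$ for $F_+$, and $m\in\sigma+2+4\Zb$ for $F_-$. Since $\chi_s$ is a Brownian motion, \eqref{eq:g} reads
\[
g_m(\rho)=e^{-\kappa m^2s/8}\,g_m(\rho e^{-s}).
\]
If $m\neq\sigma$, then $|m|\ge2-\sigma>1$, and so $\kappa m^2/8>1/2>\beta-x_2$. Letting $s\to\infty$ gives $g_m=0$. The remaining coefficient $g_\sigma$ is proportional to $\rho^{-\kappa\sigma^2/8}$. By~\eqref{eq:par} and~\eqref{eq:M}, $f$ is proportional to $M$.
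\end{proof}

\subsection{Recursion in the scale}
\label{sec:rec}

Let $D^R$ be a lattice approximation of the disc of radius $R/2$, marked at two fixed opposite points. We define
\[
\lambda(R)=F_+(D^R)/M(D^R),\qquad B(R)=R^{\beta-\sigma}|\lambda(R)|.
\]
The sequence $R_n$ above was arbitrary. So for every tame sequence $D_n/R_n\to D$ with $\rho\le1$,
\begin{equation}\label{eq:rankone}
F_+(D_n)=\lambda(R_n)M(D_n)+o\big(R_n^{-\beta}A_+(R_n)\big).
\end{equation}
We must now pass from Dobrushin domains back to arbitrary link patterns.

\begin{prop}\label{prop:close}
There is a constant $C_1$ such that, as $R\to\infty$,
\begin{equation}\label{eq:close}
R^\beta N_+(R)\le C_1B(R)+o(A_+(R)),\qquad N_-(R)\le CR^{-\beta}.
\end{equation}
\end{prop}
\begin{proof}
Take $R_n\to\infty$, a subsequence along which $f=\lambda M$, and link patterns of $\Lambda_{R_n}$ which attain $N(R_n)$. For $j=3,4,\dots$, follow all strands from $\partial\Lambda_{R_n}$ until they return or reach $\Lambda_{2^{-j}R_n}$. Let $J$ be the first $j$ for which at most two strands reach this box. By Lemma~\ref{lm:four}, $\Pb(J\ge j)\le C2^{-j}$.

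Suppose that $J=j$. If no strand arrives, or if the two which arrive do not belong to $\gamma$, the conditional value of $F$ is zero. Otherwise it is the value of $F$ in an explored domain whose conformal radius is comparable to $2^{-j}R_n$, and less than $R_n$.

We apply Lemma~\ref{lm:tame}. In the tame case, the limit of $|F|/Z_n$ is at most $C|\lambda|2^{j\sigma}$. If $\sin\theta\to0$, Theorem~\ref{thm:RSW} shows that, with probability tending to one, a path of the opposite colour separates the short arc from $\Lambda_{2^{-j-1}R_n}$. Then $F/Z_n\to0$ by~\eqref{eq:triv}. On $\{J>k\}$ we use~\eqref{eq:N} instead. Bounded convergence gives
\[
\limsup_n\frac{N(R_n)}{Z_n}\le C|\lambda|\sum_{j\le k}2^{-j(1-\sigma)}+C2^{-k(1-\beta)}.
\]
Letting $k\to\infty$, the left side is at most $C|\lambda|$.

For $F_+$ we have $|\lambda|=\lim B(R_n)/A_+(R_n)$, which proves the first estimate. For $F_-$ we have $\lambda=0$, so $R^\beta N_-(R)=o(A_-(R))$. The running maximum $A_-$ is then eventually constant, which is the second estimate.
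\end{proof}

Every tile can be brought to the origin, with the right colouring, by a translation and possibly a quarter turn. This multiplies $F_+$ and $M$ by the same phase, and preserves $|F_-|$. So our estimates apply to all tiles, and we have proved the second bound in~\eqref{eq:bounds}.

\section{Boundary passage probability and normalisation}
\label{sec:bdry}

\subsection{The strip identity}

In the strip, let $\gamma$ run upwards, with $W=\pi/2$ at the middle of each boundary half-turn. At the two ends of a half-turn, $W$ equals $0$ and $\pi$. By~\eqref{eq:CR} and periodicity, the sum of $F$ over two consecutive vertical sides is the same on every vertical line. Hence, for any two vertically adjacent tiles $z,z'$,
\begin{equation}\label{eq:strip}
(F_+-F_-)(z)+(F_+-F_-)(z')=2\cos(\pi\sigma/2)\,e^{-i\pi\sigma/2}\,\wh P_b^{(L)}.
\end{equation}
In particular, $\wh P_b^{(L)}$ is the same on both walls.

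\begin{lm}\label{lm:lower}
We have $\wh P_b^{(L)}\ge L^{-\sigma-o(1)}$.
\end{lm}
\begin{proof}
Consider a half-box of radius $R$ with a free base and three wired sides. Let $u(r,R)$ be the probability that the concentric half-box of radius $r$ is connected to the wired arc. This happens whenever $\gamma$ meets it. SLE hits a boundary interval of length $1/K$ with probability of order $K^{-(8/\kappa-1)}=K^{-\sigma}$~\cite{RS}. So Theorem~\ref{thm:SLE} gives $\liminf_{r\to\infty}u(r,Kr)\ge cK^{-\sigma}$.

With probability at least $c$, a primal arch joins the base to itself between the radii $R/2$ and $R$. Use FKG, condition on the outermost arch, and compare boundary conditions. This gives
\[
u(r,R')\ge c\,u(r,R)\,u(R/2,R')\qquad(2r\le R\le R').
\]
Iterating with a large fixed ratio $K$, and then letting $K\to\infty$, we get $u(1,R)\ge R^{-\sigma-o(1)}$. Finally, $\wh P_b^{(L)}$ is the probability that a primal corner on the free wall is connected to the wired wall. One more arch, joined to the wired wall, gives $\wh P_b^{(L)}\ge c\,u(1,L/2)$.
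\end{proof}

\begin{prop}\label{prop:slow}
For large $R$ we have $A_+(R)\le CB(R)$. Moreover $\lambda(tR)\sim\lambda(R)$ for every $t>0$, and $F_+(D_n)\sim\lambda(R_n)M(D_n)$ for every tame sequence $D_n/R_n$. Finally,
\begin{equation}\label{eq:lamP}
\lambda(L)\sim\cos(\pi\sigma/2)\,L^\sigma\wh P_b^{(L)}.
\end{equation}
\end{prop}
\begin{proof}
By~\eqref{eq:strip}, Lemma~\ref{lm:lower} and the bound on $N_-$, the function $A_+$ is unbounded. At a large radius $R_0$ where it sets a record, \eqref{eq:close} gives $A_+(R_0)\le2C_1B(R_0)$.

Apply~\eqref{eq:rankone} to the domains $D^{tR}$. Uniformly in $t\in[1/2,1]$,
\begin{equation}\label{eq:B}
B(tR)=t^{\beta-\sigma}B(R)+o(A_+(R)).
\end{equation}
Suppose that $A_+(R/2)\le2C_1B(R/2)$. By~\eqref{eq:close} and~\eqref{eq:B},
\[
A_+(R)\le\max\big(2^{1+\sigma-\beta},1\big)\,C_1B(R)+o(A_+(R)).
\]
Since $\beta>\sigma$, this gives $A_+(R)\le2C_1B(R)$ when $R$ is large. The inequality therefore holds at all radii $2^kR_0$. By~\eqref{eq:B}, it holds at all large radii with a larger constant.

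The error in~\eqref{eq:rankone} is now negligible compared with the main term. This gives $\lambda(tR)\sim\lambda(R)$, which also removes the restriction $\rho\le1$. In the strip we have $M\sim e^{-i\pi\sigma/2}L^{-\sigma}$. Approximating it by sufficiently long rectangles, we obtain~\eqref{eq:lamP} from~\eqref{eq:strip}.
\end{proof}

\subsection{A conserved flux}
\label{sec:flux}

So far $\lambda(R)$ is only slowly varying, and it could contain a power of $\log R$. The bound on $F_-$ excludes this.

\begin{prop}\label{prop:flux}
The limit $\lambda_Q=\lim_{R\to\infty}\lambda(R)$ exists and lies in $(0,\infty)$.
\end{prop}
\begin{proof}
We now put the corners of the tiles on $\Zb^2$. Consider a box with reflecting walls, with its base on the real axis, within a bounded distance of $[-n,n]\times[0,2n]$. Let $a$ be the side $[0,1]$, with $W(a)=\pi/2$, and let $b$ be at the middle of the top wall.

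At the ends of a half-turn on the base, $W=\pm\pi/2$ to the right of $a$, and $W=\pi\pm\pi/2$ to the left. So the increment of $H$ across the two sides of a half-turn is real on the right, and lies in $e^{-i\pi\sigma}\mathbb R$ on the left. In both cases it becomes real when multiplied by $z^{\sigma-1}$.

Fix a smooth function $\psi$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Put $\psi_t(z)=\psi(|z|/t)$ and, for $1\ll r\le n$,
\[
\xi(z)=z^{\sigma-1}\big(\psi_n(z)-\psi_r(z)\big).
\]
Stokes' formula in the upper half-plane reads
\[
\int_{\mathbb R}\xi\,dH=2i\iint\big(\partial H\,\bar\partial\xi-\bar\partial H\,\partial\xi\big)\,dx\,dy .
\]
Since $|F(e)|\le1$, the gradient of $H$ is bounded. Also $\nabla^k\xi=O(|z|^{\sigma-1-k})$, and $\xi$ vanishes for $|z|\le r/4$. Freeze $\xi$ on each half-turn and $\nabla\xi$ on each tile. The total error is $O(r^{\sigma-1})$, and the left side becomes real. By~\eqref{eq:close}, and since $\sigma<\beta<1$,
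\[
\sum_z|F_-(z)\,\partial\xi(z)|\le C\sum_{|z|\ge r/4}({\rm Im}\,z)^{-\beta}|z|^{\sigma-2}\le Cr^{\sigma-\beta}.
\]
Taking imaginary parts, we obtain
\begin{equation}\label{eq:flux}
{\rm Re}\,I_n-{\rm Re}\,I_r=O(r^{\sigma-\beta}),\qquad I_t=\sum_zF_+(z)\,z^{\sigma-1}\,\bar\partial\psi_t(z).
\end{equation}

Let $r\to\infty$, with any $n\ge r$, and let $t\in\{r,n\}$. Take a tile $z$ in the support of $\bar\partial\psi_t$, with ${\rm Im}\,z$ comparable to $t$. Seen from $z$ and rescaled by $t$, the box converges along subsequences to a square or a half-plane, and is tame. So $F_+(z)\sim\lambda(t)\Phi'(z)^\sigma$. Near the base, Proposition~\ref{prop:slow} provides the integrable bound $|F_+(z)|\le C|\lambda(t)|\,t^{-\sigma}(t/{\rm Im}\,z)^\beta$. Therefore
\[
I_t=\lambda(t)\Big(\iint_{{\rm Im}\,z>0}\frac{(z\Phi'(z))^\sigma}{z}\,\bar\partial\psi_t\,dx\,dy+o(1)\Big),
\]
where $\Phi$ now refers to the exact square, marked at $0$ and $2in$.

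By reflection, $z\Phi'(z)$ extends to an even, non-vanishing holomorphic function on $\{|z|<n\}$, equal to $1/\pi$ at $0$. The integral is thus half of the integral over the plane, and it equals $-\pi^{1-\sigma}/2$ by the Cauchy--Pompeiu formula.

By~\eqref{eq:lamP} and Lemma~\ref{lm:lower}, we have $\lambda(t)\sim|\lambda(t)|\ge t^{-o(1)}$. So~\eqref{eq:flux} shows that $|\lambda(n)|/|\lambda(r)|\to1$ as $r\to\infty$, uniformly in $n\ge r$. Hence $\log|\lambda(R)|$ converges.
\end{proof}

This completes the proof of the results. For~\eqref{eq:main}, take any tiles $z_\delta\to z\in D$, and apply Propositions~\ref{prop:slow} and~\ref{prop:flux} to the tame sequence $D_\delta-z_\delta$. As the tiles are arbitrary, the convergence is locally uniform. The first bound in~\eqref{eq:bounds} follows from $A_+\le CB$ and~\eqref{eq:triv}. Finally, \eqref{eq:Pb} follows from~\eqref{eq:lamP}.

\subsection{The amplitude for percolation}
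\label{sec:perco}

For $Q=1$, Ikhlef and Ponsaing~\cite{IP} give
\[
\wh P_b^{(L)}=\frac{3}{4^L}\,\omega_L^2,\qquad \omega_L=\frac{A(L)}{N_8(L+1)\,A_V(L)},
\]
where, in their notation,
\begin{gather*}
A(L)=\prod_{j=0}^{L-1}\frac{(3j+1)!}{(L+j)!},\qquad
N_8(2m)=\prod_{j=0}^{m-1}\frac{(3j+1)(6j)!\,(2j)!}{(4j)!\,(4j+1)!},\\
A_V(2m+1)=\prod_{j=0}^{m-1}\frac{(3j+2)(6j+3)!\,(2j+1)!}{(4j+2)!\,(4j+3)!}.
\end{gather*}
We use this formula only to evaluate $\lambda_1$. The products give $\omega_1=1$ and $\omega_{2m+1}/\omega_{2m-1}=4(6m+1)/(6m+2)$. For $L=2m-1$, it follows that
\[
\wh P_b^{(L)}=\frac34\prod_{j=1}^{m-1}\Big(\frac{j+1/6}{j+1/3}\Big)^2\sim3\cdot2^{1/3}\,\frac{\Gamma(1/3)^2}{\Gamma(1/6)^2}\,L^{-1/3}.
\]
(This amplitude, about $0.8755$, differs from the Barnes-function expression printed in the arXiv version of~\cite{IP}.) Multiplying by $\cos(\pi/6)$ gives $\lambda_1\approx0.7582$. For bond percolation in any Jordan domain, we thus have
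\[
\delta^{-1/3}F_+(z)\longrightarrow\frac{3^{3/2}\,\Gamma(1/3)^2}{2^{2/3}\,\Gamma(1/6)^2}\;\Phi'(z)^{1/3}.
\]

\section{Perspectives}
\label{sec:persp}

We have shown that the lattice parafermion converges to its predicted holomorphic limit, with a pure power normalisation, for $1\le Q<4$. The argument goes from SLE to the observable, so it does not give a new proof of Theorem~\ref{thm:SLE}.

Several questions remain. The conjecture is also made for $0<Q<1$, where FKG fails, and for arbitrary simply connected domains. For such domains we have the bounds~\eqref{eq:bounds}, but we identify the limit only along tame approximations. At $Q=4$, both condition~\eqref{eq:beta} and the boundary crossing estimates are unavailable. Finally, \eqref{eq:Pb} expresses $\lambda_Q$ through the ground state of an integrable transfer matrix, which suggests that the Bethe ansatz could give it in closed form for every $Q$.

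\end{document}
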